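\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ptl}{\partial}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\nm}{\mathbf{N}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Integral currents in contact sub-Riemannian manifolds]{Compactness of integral currents and existence of area minimizers in contact sub-Riemannian manifolds}
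\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the closure, compactness and boundary rectifiability theorems of Federer and Fleming for the intrinsic currents of a contact sub-Riemannian manifold, in every dimension. As a consequence, Plateau's problem has a rectifiable solution in every codimension, in particular in the Heisenberg groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Existence theorems for geometric variational problems need a class of generalized surfaces that is closed under limits and whose members still have tangent planes and integer multiplicities. In a Riemannian manifold such a class is given, in all dimensions, by the integral currents of Federer and Fleming \cite{FF}.

In a contact sub-Riemannian manifold $M^{2n+1}$ the case of boundaries of regions is well understood. Sets of finite perimeter satisfy a compactness theorem \cite{GN}, and Franchi, Serapioni and Serra Cassano \cite{FSSC1} showed that their reduced boundaries are intrinsically rectifiable. Isoperimetric regions were obtained by Leonardi and Rigot \cite{LR} in Carnot groups, and by Galli and Ritor\'e \cite{GR} in contact manifolds with a cocompact group of contact isometries. Their identification with Pansu's balls in the Heisenberg groups $\hh^n$ is the subject of recent preprints by Chen, Kao and Lien \cite{CKL1}, \cite{CKL2}.

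For surfaces of arbitrary dimension $m$, Franchi, Serapioni and Serra Cassano \cite{FSSC2} introduced intrinsic regular submanifolds, and currents dual to Rumin's complex \cite{Ru}. When $m\le n$ these are ordinary currents tangent to the contact distribution, and the classical theorems apply. When $m\ge n+1$ the situation is very different. The area of a smooth submanifold $\Sg$ of codimension $k=2n+1-m$ is
\begin{equation}\label{eq:area}
A(\Sg)=\int_\Sg |(N_1)_h\wedge\dots\wedge(N_k)_h|\,d\Sg,
\end{equation}
where $(N_i)_h$ are the horizontal projections of an orthonormal basis of normals. It does not control the Riemannian area, and intrinsic regular submanifolds may be Riemannian fractals \cite{KSC}. The metric currents of Ambrosio and Kirchheim \cite{AK} vanish in this range, see \cite{FP}. The basic question is therefore whether a limit of integer rectifiable currents, with bounded mass and boundary mass, is again integer rectifiable.

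Several parts of a theory are available. Vittone \cite{Vi} proved a constancy theorem for these currents and deduced Rademacher's theorem for intrinsic Lipschitz graphs. Julia and Pansu \cite{JP} proved flat compactness of normal currents, which does not give rectifiability of the limit. Canarecci \cite{Ca} studied slices by level sets with a compactness theorem in view, and pointed out the difficulty in the middle dimension $m=n+1$, where the boundary operator has order two. As far as we know, the question was open for all $n+1\le m\le 2n$, except for cycles of codimension one, which reduce to sets of finite perimeter.

Our main result, Theorem~\ref{th:main}, answers it in every contact sub-Riemannian manifold and for every $m$. \emph{A sequence of integer rectifiable currents with locally bounded mass and boundary mass subconverges to an integer rectifiable current, and the boundary of an integer rectifiable current is integer rectifiable whenever it has locally finite mass.} In Theorem~\ref{th:plateau} we deduce that mass minimizers exist with prescribed boundary or homology class. In $\hh^n$, and in any pseudo-hermitian manifold, they minimize the area \eqref{eq:area}.

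We follow the scheme of White \cite{Wh} and Ambrosio and Kirchheim \cite{AK}, who recognize rectifiable currents from their zero-dimensional slices. We slice by the cosets of horizontal $k$-dimensional subgroups of $\hh^n$. Intersections with horizontal cells were used by Young \cite{Yo} to prove filling inequalities. Proposition~\ref{prop:structure} says that a normal current is integer rectifiable exactly when these slices are integer combinations of points. Its last step, from tangent planes to rectifiability through Whitney's theorem, is the one in \cite{FSSC1}.

Three difficulties have to be overcome. First, the classical $BV$ estimate for slices is not available. We replace it by Lemma~\ref{lem:slices}, which, like the result of \cite{JP}, comes from a homotopy formula for Rumin's complex. It gives both convergence of the slices and a lower density bound, without cutting the current and without a deformation theorem. Second, one must show that blow-ups are planes, with no Lipschitz condition and without knowing that their orientation is simple. This is Proposition~\ref{prop:plane}. Here the contact structure is essential: other Carnot groups contain nowhere differentiable intrinsic Lipschitz graphs \cite{JNV}. Third, the boundary of an $(n+1)$-dimensional current cannot be sliced by horizontal planes. We study it through its linking numbers with Legendrian cycles.

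Section~\ref{sec:prelim} contains the definitions. The estimate for slices is proved in Section~\ref{sec:slices}, the classification of blow-ups in Section~\ref{sec:constant}, and the rectifiability criterion in Section~\ref{sec:structure}. Section~\ref{sec:boundary} deals with boundaries. The main theorems are stated and proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

A \emph{contact sub-Riemannian manifold} $(M^{2n+1},g_{\mathcal H},\theta)$ carries a one-form $\theta$ such that $\omega:=d\theta$ is non-degenerate on $\mathcal H:=\ker\theta$, and a metric $g_{\mathcal H}$ on $\mathcal H$. We declare the Reeb field $Z$ to be unitary and orthogonal to $\mathcal H$, and write $\vol$ for the volume form. The metric is \emph{compatible} if $\omega|_{\mathcal H}$ is a multiple of the K\"ahler form of an orthogonal complex structure, as in a pseudo-hermitian manifold. A covector is horizontal if $\iota_Z$ kills it, and $d_H$ is the horizontal part of $d$. We put $Q:=2n+2$. Whenever $m\ge n+1$ we write
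\[
k:=2n+1-m\in\{0,\dots,n\}.
\]

We use some standard symplectic linear algebra. Multiplication by $\omega$ is injective on horizontal $j$-covectors for $j\le n-1$, and bijective onto the $(n+1)$-covectors for $j=n-1$. For $k\le n$, each horizontal $k$-covector is congruent modulo $\omega$ to a unique primitive one. An $n$-covector $\tau$ is primitive when $\omega\wedge\tau=0$. The primitive $k$-vectors, those annihilated by all multiples of $\omega$, form an irreducible $Sp(2n,\rr)$-module. In particular, a $k$-covector vanishing on all isotropic $k$-planes is a multiple of $\omega$. By analyticity it is enough that it vanishes on a non-empty open set of them.

\subsection*{Currents}
Let $I^j$ be the space of $j$-forms $\theta\wedge\alpha+\omega\wedge\beta$, and $J^j$ the space of $j$-forms $\varphi$ with $\theta\wedge\varphi=\omega\wedge\varphi=0$. Rumin's complex \cite{Ru} consists of the $j$-forms modulo $I^j$ for $j\le n$, and of $J^j$ for $j\ge n+1$. Its differential $d_c$ is induced by $d$, except in degree $n$. There each class has a representative $\gamma$ with $d\gamma\in J^{n+1}$, and $d_c[\gamma]:=d\gamma$. The complex is invariant under contact transformations and computes the de Rham cohomology.

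An \emph{$m$-current} is a continuous linear functional $T$ on compactly supported Rumin $m$-forms, and $\ptl T:=T\circ d_c$, see \cite{FSSC2}. For $m\le n$ it is an ordinary current vanishing on $I^m$, and we give it its Riemannian mass. For $\varphi\in J^m$ and a horizontal $k$-covector $\xi$ we define $\langle\xi,\varphi\rangle$ by $\xi\wedge\varphi=\langle\xi,\varphi\rangle\vol$. This pairing identifies $J^m$ with the primitive $k$-vectors. The comass and the \emph{mass} are
\[
\|\varphi\|:=\max\{\langle\xi,\varphi\rangle:\xi\text{ simple},\ |\xi|=1\},\qquad
\mass(T):=\sup\{T(\varphi):\|\varphi\|\le1\}.
\]
If $T$ has locally finite mass, with mass measure $\mu=\|T\|$, then $T(\varphi)=\int\langle\tau,\varphi\rangle\,d\mu$ for a Borel field $\tau$ of primitive $k$-covectors of unit dual norm. We write $T=\tau\mu$. We say that $T$ is \emph{normal} if $\nm(T,K):=\|T\|(K)+\|\ptl T\|(K)$ is finite for all compact sets $K$.

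\begin{lemma}\label{lem:calibration}
Let $\xi$ be a unit simple horizontal $k$-covector, $1\le k\le n$. If the metric is compatible, there is $\varphi\in J^m$ with $\langle\xi,\varphi\rangle=\|\varphi\|=1$. For any metric, $\xi$ is non-zero on some isotropic $k$-plane.
\end{lemma}

\begin{proof}
The second claim does not depend on the metric and follows from the first. Identify $\mathcal H$ and its dual with $\cc^n$, and let $l=\lfloor k/2\rfloor$. Write $\xi=e_1\wedge\dots\wedge e_k$, with $e_i$ orthonormal and $\omega(e_a,e_b)=0$ unless $\{a,b\}=\{2j-1,2j\}$. The complex spans of these pairs, and of $e_k$ if $k$ is odd, are mutually orthogonal. As $k\le n$, we can enlarge the spans of the pairs to complex $2$-planes $E_1,\dots,E_l$ keeping orthogonality. In $E_j$ the element
\[
\phi_j:=e_{2j-1}\wedge e_{2j}-*(e_{2j-1}\wedge e_{2j})
\]
is anti-self-dual, hence primitive, and it is the K\"ahler form of an orthogonal complex structure. The product $\phi_1\wedge\dots\wedge\phi_l$ is primitive. It is the average over $\varepsilon\in\{\pm1\}^l$ of $\varepsilon_1\cdots\varepsilon_l(\sum\varepsilon_j\phi_j)^l/l!$, so its comass is at most one by Wirtinger's inequality. Multiplying by $e_k$ if $k$ is odd, we get a primitive $k$-vector of comass at most one whose product with $\xi$ is one.
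\end{proof}

\subsection*{The Heisenberg group and horizontal slices}
By Darboux's Theorem, local questions can be studied in $\hh^n=\rr^n\times\rr^n\times\rr$, with product $(x,y,t)(x',y',t')=(x+x',y+y',t+t'-y\cdot x')$ and
\[
\theta=dt+\sum_i y_i\,dx_i,\qquad X_i=\ptl_{x_i}-y_i\ptl_t,\qquad Y_i=\ptl_{y_i},\qquad Z=\ptl_t=[X_i,Y_i].
\]
A change of metric changes masses by locally bounded factors, so in a chart we take $X_i,Y_i$ orthonormal. We write $z=(x,y)$. The dilations $\delta_r(z,t)=(rz,r^2t)$ are contact automorphisms, and every linear symplectic map of $\mathcal H$ induces one. We denote by $B(p,r)$ the closed balls of a left-invariant homogeneous distance $d$ with the Besicovitch covering property, which exists by \cite{LDR}, and put $B_r:=B(0,r)$. The differentiation theorem holds for all Radon measures with respect to these balls.

Let $V$ be an isotropic $k$-plane with a basis $v_1,\dots,v_k$. We regard it also as a subgroup of $\hh^n$, and write $\tau(V):=\tau(v_1,\dots,v_k)$. The form $\Om_V:=\iota_{v_k}\cdots\iota_{v_1}\vol$ is closed, belongs to $J^m$, and satisfies $\langle\tau,\Om_V\rangle=\tau(V)$. It is the pull-back of a volume form $dw$ by the projection $\pi:\hh^n\to W:=\hh^n/V\cong\rr^m$. By invariance,
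\begin{equation}\label{eq:proj}
|\pi(B(p,r))|=c\,r^{Q-k}.
\end{equation}
To a current $T=\tau\mu$ in an open set $U\subset\hh^n$ we associate the signed measure $T_V:=\tau(V)\mu$, so that $T_V(f)=T(f\Om_V)$.

\begin{definition}
$T$ has \emph{integer slices} if, for every isotropic $k$-plane $V$, we have $T_V=\int_W T_w\,dw$, where $T_w$ is a measurable family of locally finite integer combinations of Dirac masses on $U\cap\pi^{-1}(w)$.
\end{definition}

In that case $|T_V|=\int|T_w|\,dw$. Enumerating the atoms measurably, we find disjoint Borel sets $\Gamma_i$, on each of which $\pi$ is injective, and integers $a_i\neq0$ with
\begin{equation}\label{eq:graphs}
T_V(A)=\sum_i a_i\,|\pi(A\cap\Gamma_i)|
\end{equation}
for all Borel sets $A\Subset U$.

\subsection*{Rectifiable currents}
A function is of class $C^1_H$ if it is continuous together with its horizontal derivatives. Such functions are local $C^1_H$ limits of smooth ones, by group convolution in a chart. A \emph{regular submanifold} of codimension $1\le k\le n$ is the zero set $\Sg$ of a map $f\in C^1_H(U,\rr^k)$ such that $\xi:=d_Hf^1\wedge\dots\wedge d_Hf^k\ne0$ on $\Sg$. The next lemma is essentially in \cite{FSSC2}, \cite{Vi}. We recall the proof to fix the normalization.

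\begin{lemma}\label{lem:regular}
There is a Radon measure $\sigma_\Sg$ on $\Sg$ such that $\cur\Sg:=(\xi/|\xi|)\,\sigma_\Sg$ is locally the limit of the currents of integration on $\{f_j=0\}$, for any smooth maps $f_j\to f$ in $C^1_H$. In a Darboux chart $\cur\Sg$ has integer slices, given by
\[
\cur\Sg_w=\sum_{p\in\Sg\cap\pi^{-1}(w)}\sgn\xi_p(V)\,\delta_p .
\]
\end{lemma}

\begin{proof}
Given $p\in\Sg$, take any isotropic $V$ with $\xi_p(V)\ne0$. There is one by Lemma~\ref{lem:calibration}. By the implicit function theorem along the cosets of $V$, near $p$ the sets $\Sg$ and $\{f_j=0\}$ are images of continuous local sections $\Phi$, $\Phi_j$ of $\pi$, and $\Phi_j\to\Phi$ uniformly. For $\varphi\in J^m$ supported near $p$ we have $df_j^1\wedge\dots\wedge df_j^k\wedge\varphi=\xi_j\wedge\varphi$. Hence
\[
\int_{\{f_j=0\}}\varphi=\int\frac{\langle\xi_j,\varphi\rangle}{|\xi_j(V)|}\circ\Phi_j\,dw\longrightarrow\int\frac{\langle\xi,\varphi\rangle}{|\xi(V)|}\circ\Phi\,dw .
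\]
This defines $\cur\Sg$ and, for every $V$, gives its slices on $\{\xi(V)\ne0\}$. On $\{\xi(V)=0\}$ the measure $\cur\Sg_V$ vanishes.
\end{proof}

For smooth $\Sg$ the measure $\sigma_\Sg$ is the area \eqref{eq:area}. In $\hh^n$ with a rotationally invariant distance it is a constant multiple of the spherical Hausdorff measure of dimension $Q-k$, see \cite{Vi}.

\begin{definition}
For $n+1\le m\le2n$, an $m$-current of locally finite mass is \emph{rectifiable} if
\[
T=\sum_i a_i\,\cur{\Sg_i}\res A_i,
\]
where $a_i\in\zz$ and the $A_i$ are countably many disjoint Borel subsets of regular submanifolds $\Sg_i$. Its \emph{area} is $\sum|a_i|\,\sigma_{\Sg_i}(A_i)$. For $m=2n+1$, rectifiable currents are the integer-valued $L^1_{loc}$ functions. For $m\le n$, they are the $m$-currents that are integer rectifiable in the Riemannian sense.
\end{definition}

Thus multiplicities are always integers. Rectifiable currents form a group, because two regular submanifolds have the same tangent plane at almost every point of their intersection, where their currents agree up to sign by Lemma~\ref{lem:regular}. The same lemma shows that the class is invariant under contact transformations, and that its members have integer slices when $m\ge n+1$. Smooth integer chains of dimension $m\ge n+1$ are rectifiable, since forms in $J^m$ vanish on their horizontal tangent planes. By Lemma~\ref{lem:calibration}, \emph{mass and area agree if the metric is compatible}. In general they are locally comparable.

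\section{An estimate for slices}\label{sec:slices}

In this section $1\le k\le n$. We need the following consequence of the hypoellipticity of Rumin's Laplacian.

\begin{theorem}[\cite{BFP1}, \cite{BFP2}]\label{th:homotopy}
Every smooth compactly supported $\varphi\in J^m$ on $\hh^n$ satisfies $\varphi=d_c(\varphi*K_1)+(d_c\varphi)*K_2$. Here $K_1$, $K_2$ are fixed matrices of kernels, smooth outside the origin and homogeneous of degree $1-Q$, except that $K_1$ has degree $2-Q$ when $m=n+1$.
\end{theorem}

We multiply the kernels by a cut-off function equal to one near the origin, and keep their names. The discarded parts are smooth, so that
\begin{equation}\label{eq:homotopy}
\varphi=d_c(\varphi*K_1)+(d_c\varphi)*K_2+\varphi*K_3,
\end{equation}
with $K_3$ smooth and all three kernels supported in a prescribed neighborhood of the origin. Let $q:=2Q$, with conjugate exponent $q'$. As $q'<Q/(Q-1)$, the kernels belong to $L^{q'}$.

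\begin{lemma}\label{lem:slices}
Fix an isotropic $k$-plane $V$, a function $f\in C_c^\infty(U)$, and a compact neighborhood $K\subset U$ of $\supp f$. For every normal $m$-current $T$ in $U$, the measure $\pi_\#(fT_V)$ has a density $u_T$ with
\[
\|u_T\|_{L^{q'}(W)}\le C\,\nm(T,K),
\]
where $C$ does not depend on $T$. If $T_j\to T$ weakly and $\nm(T_j,K)$ is bounded, then $u_{T_j}\to u_T$ in $L^{q'}(W)$.
\end{lemma}

\begin{proof}
Take $g\in C_c^\infty(W)$ with $\|g\|_{L^q}\le1$, and let $\varphi:=f\,\pi^*(g\,dw)\in J^m$. Since $g\,dw$ has top degree in $W$,
\[
d_c\varphi=(g\circ\pi)\,df\wedge\Om_V
\]
contains no derivative of $g$. So $\varphi$ and $d_c\varphi$ are bounded in $L^q$ independently of $g$. By \eqref{eq:homotopy},
\[
\int g\,d\pi_\#(fT_V)=\ptl T(\varphi*K_1)+T\big((d_c\varphi)*K_2+\varphi*K_3\big).
\]
If the kernels have small support, the forms on the right are supported in $K$. They are uniformly bounded and equicontinuous, by H\"older's inequality and the continuity of translations in $L^{q'}$. The bound follows by duality. By Arzel\`a-Ascoli's Theorem, the right side evaluated at $T_j-T$ tends to zero uniformly in $g$, which gives the convergence.
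\end{proof}

\begin{lemma}\label{lem:closed}
Let $T_j\to T$ weakly in $U$, with $\nm(T_j,K)$ bounded for every compact $K\subset U$. If all $T_j$ have integer slices, so does $T$. Moreover, given $V$, almost every slice $T_w$ is the weak limit of a subsequence of $(T_j)_w$.
\end{lemma}

\begin{proof}
Let $\mathcal F\subset C_c^\infty(U)$ be countable and dense in $C_c(U)$. By Lemma~\ref{lem:slices}, along a subsequence, $(T_j)_w(f)$ converges to the density of $\pi_\#(fT_V)$ at $w$, for all $f\in\mathcal F$ and almost all $w$. Choose a continuous function $\psi>0$ on $U$ with $|(T_j)_V|(\psi)$ bounded. By Fatou's Lemma, $\liminf_j|(T_j)_w|(\psi)$ is integrable in $w$. So, for almost every $w$, a further subsequence has locally bounded mass and converges to a locally finite integer combination $T_w$ of Dirac masses. The values $T_w(f)$, $f\in\mathcal F$, are the above densities. Hence $w\mapsto T_w$ is measurable and $T_V=\int T_w\,dw$.
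\end{proof}

\section{Cycles with constant orientation}\label{sec:constant}

In this section $1\le k\le n$, $\tau$ is a constant primitive $k$-covector, and $\nu\ge0$ is a Radon measure on $\hh^n$ with $\ptl(\tau\nu)=0$. We fix an isotropic plane $V$ with $\tau(V)\ne0$. Applying an automorphism, we assume that $V=\spn(X_1,\dots,X_k)$ and $\tau(V)=1$.

Let $L^{-1}$ be a left inverse of the multiplication by $\omega$ on horizontal $(k-1)$-covectors. Put $b(\zeta):=-L^{-1}(\zeta\wedge\tau)$ for a horizontal $1$-covector $\zeta$, and $\beta:=b(d_H\nu)$.

\begin{lemma}
In the sense of distributions,
\begin{equation}\label{eq:system}
d_H\nu\wedge\tau+\omega\wedge\beta=0,\qquad (Z\nu)\,\tau=d_H\beta .
\end{equation}
\end{lemma}

\begin{proof}
The form $\alpha:=\nu\tau+\theta\wedge\beta$ satisfies
\[
d\alpha=(d_H\nu\wedge\tau+\omega\wedge\beta)+\theta\wedge\big((Z\nu)\tau-d_H\beta\big).
\]
If $k<n$, the cycle condition says that $d_H\nu\wedge\tau$ is a multiple of $\omega$, which is the first equation. Then $d^2\alpha=0$ gives $\omega\wedge((Z\nu)\tau-d_H\beta)=0$, and the second follows since $k\le n-1$.

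If $k=n$, the first equation holds by the definition of $\beta$. So $\theta\wedge d\alpha=0$, and differentiating we get $d\alpha\in J^{n+1}$. For a compactly supported $n$-form $\gamma$ with $d\gamma\in J^{n+1}$ we have $0=\int\alpha\wedge d\gamma=\pm\int d\alpha\wedge\gamma$. These forms represent all classes modulo $I^n$, so $d\alpha=0$.
\end{proof}

\begin{lemma}[Vertical invariance]\label{lem:vertical}
If $\sup_p\nu(B(p,1))<\infty$, then $Z\nu=0$.
\end{lemma}

\begin{proof}
Assume first $k<n$. We evaluate the first equation in \eqref{eq:system} on the isotropic planes $V+\rr X_n$ and $V+\rr Y_n$. This gives $v,v'\in V$ with $(X_n+v)\nu=(Y_n+v')\nu=0$. The bracket of these two fields is $Z$.

Assume now $k=n$. Contracting $\omega\wedge\tau=0$ gives $\omega\wedge\iota_v\tau=-\iota_v\omega\wedge\tau$. Since $\iota_{Y_i}\omega=dx_i$ and $\iota_{X_i}\omega=-dy_i$, we get $\beta=\sum_i(X_i\nu\,\iota_{Y_i}\tau-Y_i\nu\,\iota_{X_i}\tau)$, and so
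\begin{equation}\label{eq:middle}
(Z\nu)\,\tau-\sum_i d_H(X_i\nu)\wedge\iota_{Y_i}\tau+\sum_i d_H(Y_i\nu)\wedge\iota_{X_i}\tau=0 .
\end{equation}
Evaluated on $V$, this reads $Z\nu-\sum a_{ij}X_jX_i\nu+\sum X_iY_i\nu=0$, where $a_{ij}$ is the value of $\tau$ on $(X_1,\dots,X_n)$ with $Y_i$ in place of $X_j$. The symplectic change $Y_i\mapsto Y_i-\frac12\sum_j(a_{ij}+a_{ji})X_j$ makes $a_{ij}$ skew-symmetric. So we may assume
\begin{equation}\label{eq:euler}
Z\nu+\sum_iX_iY_i\nu=0 .
\end{equation}

The measure $\nu$ is tempered. Let $\hat\nu(\kappa,y,\lambda)$ be its Fourier transform in $(x,t)$. Suppose that $\hat\nu$ vanishes on $\{\lambda>0\}$. As $\nu$ is real, $\hat\nu$ is then supported in $\{\lambda=0\}$. For each test function $\chi$, the bounded function $s\mapsto\int\chi(z,t+s)\,d\nu$ has spectrum in $\{0\}$, so it is constant, and $Z\nu=0$.

Suppose instead that $\hat\nu$ does not vanish on $\{\lambda>0\}$. On this set we use the coordinates $(u,\kappa,\lambda)$, where $u:=(\kappa-\lambda y)/\sqrt\lambda$. The fields $X_j$, $Y_j$, $Z$ become $i\sqrt\lambda\,u_j$, $-\sqrt\lambda\,\ptl_{u_j}$, $i\lambda$. After division by $\lambda$, system \eqref{eq:middle} involves only $u$. Testing $\hat\nu$ against a suitable function of $(\kappa,\lambda)$, we obtain a distribution $F\ne0$ on $\rr^n$ that solves \eqref{eq:middle} and \eqref{eq:euler} with
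\[
X_j=iu_j,\qquad Y_j=-\ptl_{u_j},\qquad Z=i .
\]
Up to sign, the principal symbol of \eqref{eq:middle} at $\eta\in\rr^n\setminus\{0\}$ is now
\[
\Big(\sum_j\eta_j\,dy_j\Big)\wedge\iota_{\sum\eta_jX_j}\tau .
\]
It is not zero, because the first factor is non-zero and vanishes on $V$, while the second does not vanish on $V$. So the system is overdetermined elliptic and $F$ is smooth. Equation \eqref{eq:euler} says that $u\cdot\nabla F=F$. Hence $F$ is a non-zero linear function.

We insert $F$ in \eqref{eq:middle}. The terms of degree three in $u$ give
\[
\sum_{j,l}u_ju_l\,dx_j\wedge\iota_{Y_l}\tau=0\qquad\text{for all }u\in\rr^n.
\]
This means that $\tau$ is invariant under the shears $(x,y)\mapsto(x,y+sx)$, with $s$ a symmetric matrix. Thus $\tau-dx_1\wedge\dots\wedge dx_n$ vanishes on all Lagrangian graphs over $V$. Being primitive, it is zero.

For $\tau=dx_1\wedge\dots\wedge dx_n$, the terms of the original system \eqref{eq:middle} that contain some $dy_j$ give $Y_jY_l\nu=0$ for all $j,l$. So $\nu$ is affine in $y$. As $\nu\ge0$, it does not depend on $y$, and \eqref{eq:euler} yields $Z\nu=0$.
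\end{proof}

Consider the complex algebraic cone
\[
\mathcal C:=\{\zeta\in(\cc^{2n})^*:\ \zeta\wedge\tau+\omega\wedge b(\zeta)=0,\ \ \zeta\wedge b(\zeta)=0\}.
\]

\begin{lemma}\label{lem:cone}
No non-zero element of $\mathcal C$ vanishes on $V$. In particular, $\mathcal C$ contains only finitely many linear subspaces of dimension $k$.
\end{lemma}

\begin{proof}
Let $\zeta\in\mathcal C\setminus\{0\}$. The second equation gives $b(\zeta)=\zeta\wedge b'$, with $b'=0$ if $k=1$. The first one then gives $\tau+\omega\wedge b'=\zeta\wedge b''$. If $\zeta$ vanished on $V$ we would get $\tau(V)=0$. So $\mathcal C$ meets a subspace of codimension $k$ only at the origin, and $\dim\mathcal C\le k$. Any $k$-dimensional subspace of $\mathcal C$ is therefore one of its irreducible components.
\end{proof}

\begin{proposition}\label{prop:plane}
Assume that $\nu\ne0$, that $\tau\nu$ has integer slices, and that almost every slice along $V$ is either zero or a single Dirac mass with a fixed weight $a\neq0$. Then $\tau\nu=\pm a\,\cur{P\times\rr}$, where $P\subset\rr^{2n}$ is an affine plane of codimension $k$. The direction of $P$ belongs to a finite set that depends only on $\tau$.
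\end{proposition}

\begin{proof}
By \eqref{eq:proj}, Lemma~\ref{lem:vertical} applies, and $\nu=\nu_0\otimes dt$. Write $z=(v,z')\in V\times\rr^{2n-k}$, and identify $W$ with $\{v=0\}$. By uniqueness of the disintegration the slices commute with vertical translations. So $a>0$ and
\[
\nu_0=a\int_A\delta_{(h(z'),z')}\,dz'
\]
for a measurable set $A$ and a measurable map $h:A\to V$.

By \eqref{eq:system}, the Fourier transform of $\nu_0$ is supported in the real points of $\mathcal C$. By Lemma~\ref{lem:cone} these lie in a cone $\{|\eta|\le C|\kappa|\}$, where $(\kappa,\eta)$ is dual to $(v,z')$. The bounded functions $g_\kappa:=\mathbf 1_A\,e^{-i\kappa\cdot h}$ depend weakly continuously on $\kappa$. Hence, for every $\kappa$, the spectrum of $g_\kappa$ lies in the ball of radius $C|\kappa|$.

For $\kappa=0$ this shows that $A$ has full measure. By the Paley-Wiener-Schwartz Theorem each $g_\kappa$ extends to an entire function of exponential type. It has no zeros, since $g_\kappa g_{-\kappa}=1$, so it is the exponential of an affine function. Therefore
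\[
\kappa\cdot\big(h(z'+e+e')-h(z'+e)-h(z'+e')+h(z')\big)\in2\pi\zz
\]
for almost all $(z',e,e')$ and all rational $\kappa$. It follows that $h$ is affine. Let $P$ be its graph. The support of $\hat\nu_0$ is the annihilator of the direction of $P$, which is thus contained in $\mathcal C$. Lemma~\ref{lem:cone} leaves finitely many possibilities for it.

Finally, $\cur{P\times\rr}=\xi\nu$ for a constant simple covector $\xi$. For isotropic $V'$ near $V$, the slices of $\tau\nu$ along $V'$ are Dirac masses of weight $\tau(V')/|\xi(V')|$. This weight is an integer and is continuous in $V'$, so it equals $a$. Hence $\tau\equiv\pm a\,\xi$ modulo $\omega$.
\end{proof}

\section{Structure of currents with integer slices}\label{sec:structure}

\begin{proposition}\label{prop:structure}
Let $T$ be a normal $m$-current in an open set $U\subset\hh^n$, with $n+1\le m\le2n$. Then $T$ is rectifiable if and only if it has integer slices.
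\end{proposition}

\begin{proof}
One implication follows from Lemma~\ref{lem:regular}. Assume that $T=\tau\mu$ has integer slices, and fix finitely many isotropic planes spanning the primitive $k$-vectors. By differentiation of measures, $\mu$-almost every point $p$ has the following properties.
\begin{enumerate}
\item[(a)] It is a Lebesgue point of $\tau$ with respect to $\mu$.
\item[(b)] $\|\ptl T\|(B(p,r))+r^Q\le C\mu(B(p,r))$ for small $r$.
\item[(c)] For one of the fixed planes $V$ we have $\tau_p(V)\ne0$, and $p$ is a $\mu$-density point of one of the sets $\Gamma$ in \eqref{eq:graphs}. We call $a$ its weight.
\end{enumerate}
We fix such a point, and allow constants to depend on it. Let $T_r$ be the image of $T$ by $p'\mapsto\delta_{1/r}(p^{-1}p')$, and $\mu_r:=\|T_r\|$. The current $T_r$ has integer slices. Left-invariant forms in $J^m$ have weight $Q-k$, so
\[
\Theta(r):=\mu_r(B_1)=r^{k-Q}\mu(B(p,r)).
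\]
Rumin forms of degree $m-1$ have weight $Q-k-1$ if $k<n$, and $Q-k-2$ if $k=n$. By (b), for fixed $R$ and small $r$,
\begin{equation}\label{eq:bdry}
\|\ptl T_r\|(B_R)\le Cr\,\mu_r(B_R).
\end{equation}

\emph{Density bounds.} By (a), (c) and \eqref{eq:proj},
\[
\big(|\tau_p(V)|-o(1)\big)\,\mu(B(p,r))\le|a|\,|\pi(B(p,r))|=Cr^{Q-k},
\]
so $\Theta$ is bounded as $r\to0$. For the lower bound take a smooth function $0\le f\le1$, supported in the interior of $B_1$ and equal to one on $B_{1/2}$. Let $u(w):=(T_r)_w(f)$. Wherever $u(w)\ne0$, the slice has mass at least one in $B_1$. Hence $|\{u\ne0\}|\le C\Theta(r)$. H\"older's inequality, Lemma~\ref{lem:slices} and \eqref{eq:bdry} give
\[
\Big|\int f\,\tau(V)\,d\mu_r\Big|=\Big|\int u\,dw\Big|\le C\,\Theta(r)^{1+1/q}.
\]
By (a), the left side is at least $c\,\Theta(r/2)-o(1)\Theta(r)$. Therefore
\[
\Theta(r/2)\le\big(C\,\Theta(r)^{1/q}+o(1)\big)\,\Theta(r).
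\]
If $\liminf_{r\to0}\Theta(r)=0$, we could find $r$ such that, by induction, $\Theta(2^{-j}r)\le2^{-j(k+1)}\Theta(r)$ for all $j$. This contradicts the bound $\Theta(s)\ge cs^k$ in (b). So
\begin{equation}\label{eq:density}
0<\liminf_{r\to0}\Theta(r)\le\limsup_{r\to0}\Theta(r)<\infty .
\end{equation}

\emph{Tangent planes.} By \eqref{eq:density}, any sequence $r_j\to0$ has a subsequence along which $\mu_{r_j}$ converges to a measure $\nu$ with $0\in\supp\nu$. By (a) and \eqref{eq:bdry}, $T_{r_j}\to\tau_p\nu$ and $\ptl(\tau_p\nu)=0$. By (c), each slice of $T_{r_j}$ along $V$ consists of at most one Dirac mass of weight $a$, plus a remainder whose mass in any ball tends to zero in $L^1(W)$. Passing to a subsequence, the remainders tend to zero for almost every $w$. Lemma~\ref{lem:closed} now shows that $\tau_p\nu$ satisfies the hypotheses of Proposition~\ref{prop:plane}.

Thus every limit of $T_r$ is $\pm a\cur{P\times\rr}$, where $P$ is one of finitely many linear subspaces. The set of limits is connected, since $r\mapsto T_r$ is weakly continuous with locally bounded mass. So there is only one limit, and we call $P(p)$ its plane. Choose, measurably in $p$, a linear map $L_p:\rr^{2n}\to\rr^k$ with kernel $P(p)$. Then $\tau_p$ is congruent modulo $\omega$ to a multiple of $L_p^1\wedge\dots\wedge L_p^k$, and
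\begin{equation}\label{eq:flat}
\lim_{r\to0}\ r^{k-Q-1}\int_{B(p,r)}|L_p(z(p')-z(p))|\,d\mu(p')=0 .
\end{equation}

\emph{Rectifiability.} By the theorems of Lusin and Egorov, $\mu$ is concentrated on countably many disjoint compact sets $K$ with the following properties. The data $V$, $\Gamma$, $a$ in (c) and the sign of $\tau_p(V)$ are constant on $K$, and $K\subset\Gamma$. The map $p\mapsto L_p$ is continuous on $K$, and $\det L_p|_V$ has constant sign. The limit \eqref{eq:flat} and the lower bound in \eqref{eq:density} are uniform on $K$.

Let $p,p'\in K$ and $r=d(p,p')$. If $|L_p(z(p')-z(p))|\ge\varepsilon r$, then the integrand in \eqref{eq:flat} is at least $\varepsilon r/2$ on a ball $B(p',c\varepsilon r)\subset B(p,2r)$, whose measure is at least $c(\varepsilon r)^{Q-k}$. This is impossible for small $r$. Hence
\[
L_p(z(p')-z(p))=o(d(p,p'))\quad\text{uniformly for }p,p'\in K.
\]
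This is the hypothesis of Whitney's Extension Theorem in $\hh^n$ \cite{FSSC1}, which gives $f\in C^1_H(\hh^n,\rr^k)$ with $f=0$ and $d_Hf=L$ on $K$. Near $K$ the zero set of $f$ is a regular submanifold $\Sg$. On $K$, the orientations of $T$ and $\cur\Sg$ are proportional modulo $\omega$ and do not vanish on $V$. By \eqref{eq:graphs} and Lemma~\ref{lem:regular}, $T_V=\pm a\cur\Sg_V$ on $K$. Hence $T\res K=\pm a\cur\Sg\res K$.
\end{proof}

\section{Rectifiability of boundaries}\label{sec:boundary}

In this section $T$ is a rectifiable $m$-current in an open set $U\subset\hh^n$, and $S:=\ptl T$ has locally finite mass.

\begin{proposition}\label{prop:high}
If $m\ge n+2$, then $S$ is rectifiable.
\end{proposition}

\begin{proof}
The current $S$ is normal, of codimension $k+1\le n$. By Proposition~\ref{prop:structure} it is enough to show that it has integer slices. Let $V=\spn(v_0,\dots,v_k)$ be isotropic, and let $V_i$ be obtained by omitting $v_i$. Take coordinates $(w,s)\in\hh^n/V\times\rr^{k+1}$ with $v_i=\ptl_{s_i}$. Then $(w,s_i)$ are coordinates on $\hh^n/V_i$. Since $d(f\Om_V)=\sum\pm(v_if)\,\Om_{V_i}$, we have
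\[
S_V=\sum_i\pm\,\ptl_{s_i}T_{V_i}.
\]
By Lemma~\ref{lem:slices} all the measures $\pi_\#(fS_V)$ are absolutely continuous, so $S_V=\int S_w\,dw$ for some signed measures $S_w$. We convolve the identity, in the variable $s$, with the characteristic function of a coordinate box. It follows that, for almost all $w$, the $S_w$-measure of almost every translate of the box inside $U$ is a signed sum of values of slices of $T$ on its faces. So it is an integer. We apply this to all boxes with rational sides.

Each point has a punctured neighborhood where $|S_w|$ has mass less than one. Almost all of our boxes contained in it have measure zero, so $S_w$ vanishes there. The mass at the point itself is then an integer.
\end{proof}

From now on $m=n+1$. Then $S$ is an ordinary $n$-cycle vanishing on $I^n$. For $h\in C_c^\infty(\rr^n)$, supported in the interior of a ball $D$, let $R_h$ be the chain
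\[
[0,1]\times D\ni(s,x)\longmapsto(x,-s\nabla h(x),sh(x)).
\]
Its boundary is $\Lambda_h-\Lambda_0$, where $\Lambda_h:=\{(x,-\nabla h(x),h(x)):x\in D\}$ is Legendrian, and
\begin{equation}\label{eq:front}
\int_{R_h}\theta\wedge dx_1\wedge\dots\wedge dx_n=\int h\,dx .
\end{equation}
A \emph{test chain} $R$ is the image of some $R_h$ by a dilation and a symplectic automorphism. For $\chi\in C_c^\infty(\hh^n)$, let $\gamma_\chi$ be the smooth compactly supported $n$-form defined by
\[
\int\psi\wedge\gamma_\chi=\int\chi(g)\Big(\int_{gR}\psi\Big)dg\qquad\text{for all $(n+1)$-forms }\psi .
\]
The \emph{linking function} of an $n$-cycle $S'$ with $\ptl R$ is the distribution $\ell_{S'}(\chi):=S'(\gamma_\chi)$, defined on the set of $g$ with $gR\subset U$.

\begin{lemma}\label{lem:link}
Let $S'$ be an $n$-cycle of locally finite mass vanishing on $I^n$.
\begin{enumerate}
\item $\ell_{S'}$ is locally a Euclidean $BV$ function. Its $BV$ norm on a compact set $G$ is bounded by a constant times the mass of $S'$ in a neighborhood of $G\cdot R$.
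\item If $U=\hh^n$ and $\ell_{S'}=0$ for all test chains, then $S'=0$.
\item If $S'$ is the boundary of a rectifiable current, then $\ell_{S'}$ is integer-valued.
\end{enumerate}
\end{lemma}

\begin{proof}
Averaging left translates, we may assume in (1) and (2) that $S'$ is given by a smooth closed form $\psi\in J^{n+1}$. Then $\ell_{S'}(g)=\int_{gR}\psi$. By Cartan's formula, its derivative along a right-invariant field $X$ is $\int_{g\ptl R}\iota_X\psi$. Integrating in $g$ we get (1).

In (2) we replace $R$ by $\delta_rR$, divide by $r^{n+2}$, and let $r\to0$. We find that the left-invariant form with value $\psi(g)$ has zero integral on all test chains. The left-invariant forms in $J^{n+1}$ with this property make up an $Sp(2n,\rr)$-submodule, which is proper by \eqref{eq:front}. So it is zero, and $\psi=0$.

In (3) we may take $R=R_h$. Let $S'=\ptl T'$. Up to sign, $d\gamma_\chi$ represents $\int\chi(g)\,g\ptl R\,dg$. As $\ptl R$ is Legendrian, $d\gamma_\chi\in J^{n+1}$, and $\ell_{S'}(\chi)=T'(d\gamma_\chi)$. Let $V=\spn(X_1,\dots,X_n)$, and write $g=vw$ with $v\in V$ and $w\in\{x=0\}\cong W$. The contact transformation
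\[
\Phi_{v,h}(x,y,t):=v\cdot(x,\,y-\nabla h(x),\,t+h(x))
\]
maps $w\Lambda_0$, which is the part of the coset $wV$ over $D$, onto $g\Lambda_h$. The preimage $T^{v,h}$ of $T'$ by $\Phi_{v,h}$ is rectifiable, and
\[
T'(d\gamma_\chi)=\pm\int_V\int_W\chi(vw)\,\big(T^{v,h}_w(w\Lambda_0)-T^{v,0}_w(w\Lambda_0)\big)\,dw\,dv .
\]
The expression in parentheses is an integer.
\end{proof}

\begin{proposition}\label{prop:middle}
If $m=n+1$, then $S$ is rectifiable.
\end{proposition}

\begin{proof}
We may assume that $U$ is bounded and $\mu:=\|S\|$ is finite. The orientation of $S$ is a horizontal $n$-vector, because $S$ vanishes on multiples of $\theta$.

\emph{Positive density.} Let $p$ be a Lebesgue point of the orientation with $\mu(B(p,r))\ge cr^Q$ for small $r$. Suppose that $\mu(B(p,r))=o(r^n)$. The quotient $\mu(B(p,r))/r^{Q+1}$ tends to infinity as $r\to0$. Taking almost maximum points of it on intervals $[1/j,r_0]$, we find $r_j\to0$ such that
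\[
\mu(B(p,sr_j))\le2s^{Q+1}\mu(B(p,r_j)),\qquad1\le s\le r_0/r_j .
\]
Let $S_j$ be the image of $S$ by $p'\mapsto\delta_{1/r_j}(p^{-1}p')$, and $\varepsilon_j:=\|S_j\|(B_1)\to0$. A subsequence of $S_j/\varepsilon_j$ has locally bounded mass and converges to a cycle $S_\infty$. This cycle is not zero, since $p$ is a Lebesgue point.

Fix a test chain. By Lemma~\ref{lem:link}, the functions $\ell_{S_j}/\varepsilon_j$ are locally bounded in $BV$, hence precompact in $L^1_{loc}$. As $\ell_{S_j}$ is integer-valued, on each compact set they vanish outside a set of measure $O(\varepsilon_j)$. So $\ell_{S_\infty}=0$, which contradicts Lemma~\ref{lem:link}(2).

The ball $B(p,r)$ lies in a Euclidean ball of radius $Cr$. Hence $\mu$ has positive Euclidean upper $n$-density $\mu$-almost everywhere. An ordinary normal current with this property is rectifiable with real multiplicity \cite[Thm.~32.1]{Si}. So $S=\sum\vartheta\,\cur{N_i}$, where $\vartheta$ is a real function and the $N_i$ are disjoint Borel subsets of oriented $C^1$ submanifolds, with horizontal tangent plane at each point of $N_i$.

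\emph{Integer multiplicity.} Fix $N=N_i$. By Lemma~\ref{lem:calibration}, every horizontal $n$-plane is transverse in $\mathcal H$ to some Lagrangian plane. So, subdividing $N$ and applying an automorphism, we may assume that $N$ lies in a $C^1$ graph over the variables $x$. Let $\rho(x,y,t):=(x,t)$.

We claim that $\rho_\#\|S-S\res N\|$ is singular with respect to the Euclidean measure $H^n\res\rho(N)$. The points of another piece $N_j$ where $\rho$ has rank less than $n$ have $H^n$-null image. At the remaining points, and on $N$, the tangent plane of the image is $\{dt+y\cdot dx=0\}$, and it determines $y$. Two rectifiable sets have the same tangent plane almost everywhere on their intersection. Since $N\cap N_j=\emptyset$, it follows that $H^n(\rho(N)\cap\rho(N_j))=0$, which proves the claim.

Hence almost every $p\in N$ is a Lebesgue point of $\vartheta\mathbf 1_N$ on the graph and satisfies, after the left translation that takes it to the origin,
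\begin{equation}\label{eq:rest}
\|S-S\res N\|\big(\{|x|\le r,\ |t|\le r\}\big)=o(r^n).
\end{equation}
Let $S_r$ be the image of $S$ by the contact transformation $(x,y,t)\mapsto(x/r,y,t/r)$, whose Lipschitz constant is $1/r$. As $r\to0$, the images of the graph converge in $C^1_{loc}$ to $V=\{y=0,t=0\}$, because the tangent plane at the origin is horizontal. By \eqref{eq:rest}, $S_r\to\pm\vartheta(p)\cur V$ with bounded mass in a fixed neighborhood $U'$ of the origin. By Lemma~\ref{lem:link}(1) and (3), the linking functions of the limit in $U'$ are integer-valued.

If $h(0)>0$ and $g$ is near $(0,0,-h(0)/2)$, then $gR_h$ meets the plane $\{x=0,t=0\}$ transversally at exactly one point. We map this plane to $V$ by a symplectic automorphism, and shrink the chain into $U'$ by a dilation. The resulting linking function equals $\pm\vartheta(p)$ on an open set. So $\vartheta(p)\in\zz$.
\end{proof}

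\section{Proof of the main results}\label{sec:main}

\begin{theorem}\label{th:main}
Let $(M^{2n+1},g_{\mathcal H},\theta)$ be a contact sub-Riemannian manifold, and let $1\le m\le2n+1$.
\begin{enumerate}
\item \emph{(Closure and compactness.)} Let $T_j$ be rectifiable $m$-currents such that $\nm(T_j,K)$ is bounded for every compact set $K\subset M$. Then a subsequence converges weakly to a rectifiable $m$-current.
\item \emph{(Boundary rectifiability.)} If $T$ is a rectifiable $m$-current and $\ptl T$ has locally finite mass, then $\ptl T$ is rectifiable.
\end{enumerate}
\end{theorem}

\begin{proof}
In (1), weak compactness of measures gives a subsequence converging to a normal current $T$. Rectifiability is a local property, so in both statements we may work in a Darboux chart.

If $m\le n$, both statements follow from the theorems of Federer and Fleming \cite{FF}, since vanishing on Rumin's ideal is preserved by limits and boundaries. If $m=2n+1$, then (1) follows from the compact embedding of horizontal $BV$ functions in $L^1_{loc}$ \cite{GN}.

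Let $n+1\le m\le2n$. The currents $T_j$ have integer slices by Lemma~\ref{lem:regular}, and so does $T$ by Lemma~\ref{lem:closed}. Proposition~\ref{prop:structure} shows that $T$ is rectifiable. Finally, (2) is Proposition~\ref{prop:high} for $m\ge n+2$, and Proposition~\ref{prop:middle} for $m=n+1$.
\end{proof}

\begin{theorem}\label{th:plateau}
Let $T_0$ be a rectifiable $m$-current of finite mass in a contact sub-Riemannian manifold $M$. When $m\ge n+1$ it may be, for instance, any compact oriented smooth submanifold with boundary.
\begin{enumerate}
\item Among the rectifiable currents $T$ with $\ptl T=\ptl T_0$ there is one of least mass.
\item If $M$ is compact and $\ptl T_0=0$, then among the rectifiable cycles in the real homology class of $T_0$ there is one of least mass.
\end{enumerate}
If the metric is compatible, in particular in $\hh^n$, these currents have least area.
\end{theorem}

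\begin{proof}
Let $T_j$ be a minimizing sequence. The currents $T_j-T_0$ are rectifiable cycles of bounded mass, even if $\ptl T_0$ has infinite mass. By Theorem~\ref{th:main}, a subsequence of $T_j$ converges weakly to a rectifiable current $T$ with $\ptl T=\ptl T_0$. In case (2) the homology class is determined by the values on $d_c$-closed forms, and these pass to the limit. The mass is a supremum of weakly continuous functionals, so $\mass(T)\le\liminf_j\mass(T_j)$. The last assertion follows from Lemma~\ref{lem:calibration} when $m\ge n+1$, and holds by definition when $m\le n$.
\end{proof}

\end{document}
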